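\documentclass[twocolumn,showpacs,aps]{revtex4}

\usepackage{amsmath,amssymb}
\newcommand{\cG}{\mathcal G}
\newcommand{\ep}{\varepsilon}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Hypersound damping in glasses: thermal and Rayleigh losses at arbitrary elastic contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Hypersound damping in vitreous silica is commonly described as a sum of thermal losses and a term quartic in frequency.
This law is proved here, in the long-wavelength limit, for a three-dimensional viscoelastic solid with short-range disorder of arbitrary contrast.
The proof includes all orders of scattering and extends through the crossover into the regime where scattering dominates.
The quartic coefficient is obtained exactly from the static fluctuations of the relaxed elastic moduli.
Applied to published data, the result limits the shear-modulus fluctuations of $v$-SiO$_2$.
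\end{abstract}

\pacs{61.43.Fs, 63.50.+x, 62.65.+k}
\maketitle

The origin of the strong damping of sound in glasses between 100~GHz and 1~THz is not settled.
The candidates are thermally activated relaxation (TAR) and anharmonicity \cite{Vac05}, resonance with soft vibrations \cite{Buc92,Ruf08}, and scattering by elastic heterogeneities \cite{Sch07}.
An experiment gives only the total linewidth $\Gamma=\alpha v$ at angular frequency $\Omega$, with $\alpha$ the energy attenuation coefficient and $v$ the velocity.
To separate the mechanisms one needs a rule for combining them.

Devos {\em et al.} \cite{Dev08} measured the longitudinal attenuation of $v$-SiO$_2$ up to nearly 250~GHz and found it dominated by anharmonicity at room temperature.
They proposed the overall description
\begin{equation}
\Gamma=\Gamma_{\rm TAR}+\Gamma_{\rm anh}+B\Omega^4 ,\label{sum}
\end{equation}
with a crossover to the last term near 400~GHz.
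Later experiments widened the range of frequencies and temperatures \cite{Later}.
Wang {\em et al.} \cite{Wan23} reached 900~GHz, observed the quartic term, and extracted its coefficient by fitting Eq.~(\ref{sum}).

Two theoretical questions remain.
The first is whether the terms add when the disorder is strong, since mixed laws such as $\Omega^{3/2}$ have also been proposed \cite{Mixed}.
The second is the contribution of elastic disorder to $B$.
Fluctuating-elasticity theory obtains it in a self-consistent Born approximation \cite{Sch07}.
Simulations have challenged that theory \cite{Car19}, shown the importance of nonaffine motion \cite{Sza22}, and suggested a logarithmic enhancement \cite{Gel16}.
Closest to the present result, Kapteijns {\em et al.} \cite{Kap21} found numerically that the Rayleigh coefficient of two-dimensional glasses is proportional to the sample-to-sample variance of the shear modulus.

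Rigorous treatments that reach the scattering time concern weak disorder in the masses \cite{Luk07} or in an on-site potential \cite{BDH,And26}.
For moduli of finite contrast, long-time homogenization gives the dispersion of the wave but stops before scattering has damped it \cite{Long}.

Here we prove Eq.~(\ref{sum}) for random elastic moduli of any fixed contrast, with an exact expression for $B$ and a bound on the remainder.
To our knowledge, the Rayleigh law itself had not been proved for such a medium.
The work is theoretical, and all data quoted are from the literature.

The model is an infinite solid of uniform density $\rho$.
For a time dependence $e^{-i\Omega t}$, its local elastic tensor is
\begin{equation}
C(x)=a(\xi(x))-i\varphi\, b(\xi(x)) .
\end{equation}
Here $\xi$ is a stationary centered Gaussian field with finitely many components.
Its covariance $K$ is a fixed smooth, compactly supported function of $x/\ell$.
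The real elasticity tensors $a(\xi)$ and $b(\xi)$ are smooth, bounded together with their first two derivatives, and uniformly positive on symmetric strains.
The ratio of the upper to the lower bound is arbitrary.
The medium is statistically isotropic: rotations and reflections, acting on $x$ and on $\xi$, preserve the law of $\xi$ and commute with $a$ and $b$.
The term $\varphi b$ is the sum of the local losses, such as TAR and anharmonicity.
Within fixed bounds, $a$ and $b$ may depend on frequency and temperature.
The small parameters are $\varphi$ and $\ep=\Omega\ell/v_0$, where $v_0$ is a fixed reference velocity.

The answer involves only static response.
Let $W(x)=1+\nabla\chi(x)$ be the matrix that converts an imposed mean displacement gradient into the local one, at equilibrium with moduli $a$.
Thus $\chi$ is the nonaffine displacement.
With $\av{\cdot}$ the disorder average, set
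\begin{equation}
a_h=\av{W^TaW},\quad b_h=\av{W^TbW},\quad \Pi=W^Ta'W ,
\end{equation}
where $a'=\partial a/\partial\xi$.
Let $\xi^s=s\xi+\sqrt{1-s^2}\,\tilde\xi$, with $\tilde\xi$ an independent copy of $\xi$, and mark quantities evaluated on $\xi^s$ by a superscript $s$.
With a sum over the components of $\xi$ understood, define
\begin{equation}
Q=\int_0^1\! ds\int\! dy'\,K(y-y')\av{\Pi^s(y)\otimes\Pi(y')} .\label{Q}
\end{equation}
The average equals $\av{\tilde\Pi(y)\otimes\tilde\Pi(y')}$, where $\tilde\Pi$ is the mean of $\Pi^{\sqrt s}$ over $\tilde\xi$.
Hence $Q$ is symmetric and nonnegative, and we may write $Q=\av{X\otimes X}$ with $X$ a centered Gaussian elasticity tensor.

This is the fluctuation tensor of homogenization theory \cite{DGO}.
In a periodic sample of volume $\mathcal V$, the derivative of the relaxed moduli with respect to $\xi(y)$ is $\Pi(y)/\mathcal V$.
By Eq.~(\ref{cov}) below, Eq.~(\ref{Q}) is therefore the infinite-volume form of $\mathcal V$ times their sample-to-sample covariance.
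The proof uses only the definition (\ref{Q}).

For a longitudinal or transverse wave, $P=L,T$, let $e_P$ be the tensor product of its unit polarization and its unit direction.
Put $\rho v_P^2=e_P\cdot a_he_P$ and $b_P=e_P\cdot b_he_P$.
The coherent wave is described by the average of $G=(-\nabla\cdot C\nabla-\rho\Omega^2)^{-1}$.
By isotropy this average reduces to two scalar functions $\bar G_P(k)$ of the wave number.

{\em Theorem.}
Fix $0\le\kappa<1/4$ and $0<\nu<1/2-2\kappa$.
For small $\ep$ and $\ep^{3+\kappa}\le\varphi\le\ep$, there are complex numbers $k_P=(\Omega/v_P)[1+O(\ep^\nu)]$ such that
\begin{equation}
\bar G_P(k)=\frac{1+O(\ep^\nu)}{\rho v_P^2\,(k^2-k_P^2)} ,\label{line}
\end{equation}
uniformly in $\varphi$ and in any bounded range of real $kv_0/\Omega$.
The width $\Gamma_P=2v_P\,\im k_P$ is
\begin{align}
\Gamma_P&=\frac{\varphi b_P}{\rho v_P^2}\,\Omega+B_P\Omega^4+O\big(\Omega\,\ep^\nu(\varphi+\ep^3)\big),\label{main}\\
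B_P&=\frac{1}{4\pi\rho^2v_P^2}\sum_{P'}\frac{\av{(e_P\cdot Xe_{P'})^2}_{\rm dir}}{v_{P'}^5}.\label{B}
\end{align}
The sum is over the three polarizations of the scattered wave, and ``dir'' adds an average over its direction.

Since $b_h$ is linear in $b$, the first term of Eq.~(\ref{main}) is itself a sum over the local mechanisms.
The crossover to the second term occurs at $\varphi\sim\ep^3$, inside the range covered.

The proof has four steps.
We first eliminate the short wavelengths, then derive an approximate Dyson equation, bound its error, and finally solve it.
The use of Gaussian integration by parts, with an error controlled by the fourth power of the Green function, follows the work of Black, Drogin, and Hern\'andez on the Anderson model \cite{BDH}.
The additions are the reduction of strong elastic disorder to a weak-coupling problem and a different way of bounding that fourth power.

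We use units with $\Omega=\rho=v_0=1$, so that $K$ has range of order $\ep$.
Put $\lambda=\ep^{3/2}$.
We write $\|F\|_r=\av{|F|^r}^{1/r}$, while $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2(\mathbb R^3)$.
A bar denotes the disorder average.
Constants in $\lesssim$, and the decay rates $\gamma>0$, may depend on $r$ but not on $\ep$ or $\varphi$.
For a deterministic $F_0$, the notation $F\prec F_0$ means $\|F\|_r\lesssim\ep^{-\delta}F_0$ for every $r$ and every $\delta>0$, uniformly in positions.
Then $|F|\le\ep^{-\delta}F_0$ except with negligible probability, where negligible means smaller than every power of $\ep$.

We need two standard Gaussian formulas \cite{NP}.
With $\partial_y$ the functional derivative with respect to $\xi(y)$, they are
\begin{gather}
{\rm Cov}(F,F')=\int_0^1\!\! ds\!\iint\! K(y-y')\av{(\partial_yF)^s\,\partial_{y'}F'},\label{cov}\\
\|F-\bar F\|_r\lesssim\lambda\,\Big\|\Big(\int|\partial_yF|^2dy\Big)^{1/2}\Big\|_r .\label{poin}
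\end{gather}
We also need two static estimates, both proved in Ref.~\cite{JO}.
First, in three dimensions $\chi$ and the skew-symmetric flux potential $\sigma$, defined by $aW=a_h+\nabla\cdot\sigma$, can be chosen so that
\begin{equation}
\|W(x)\|_r\lesssim1,\qquad \|\chi(x)\|_r+\|\sigma(x)\|_r\lesssim\ep .\label{corr}
\end{equation}
Second, the finite-energy solution of $-\nabla\cdot C\nabla u=\nabla\cdot g$, with $g$ random, obeys
\begin{equation}
\int\|\nabla u\|_{r}^p\,dx\lesssim\int\|g\|_{r'}^p\,dx\label{CZ}
\end{equation}
for $1<p<\infty$ and $1\le r<r'$.
These results hold for uniformly elliptic systems, not necessarily symmetric, whose coefficients are Lipschitz functions of a Gaussian field such as $\xi$.
Our problem takes that form once real and imaginary parts are separated and a small multiple of $({\rm tr}\nabla u)^2-{\rm tr}[(\nabla u)^2]$ is added to the energy.
This addition leaves the differential operator unchanged.

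The first step is to remove the resonance.
Let $H=-\nabla\cdot C\nabla-1$, $T=e^{\Delta/2}$, and $S=S_0T^2$.
By Korn's inequality, $H+S^2$ is coercive on the Sobolev space $H^1$ for a large fixed $S_0$.
Define
\begin{equation}
\begin{gathered}
R=(H+S^2)^{-1},\qquad Y=SRS,\\
V=S_0\nabla RT,\qquad U=VT=\nabla RS .
\end{gathered}
\end{equation}
A subscript $h$ denotes the same operators with $C$ replaced by $a_h$.
The kernels of $Y_h$, $V_h$, and $U_h$ are smooth and decay exponentially, because their symbols are analytic in a strip and have Gaussian tails.
We claim that
\begin{equation}
\begin{gathered}
\|V(y,x)\|_r\lesssim e^{-\gamma|x-y|},\\
\|V(y,x)-W(y)V_h(y-x)\|_3\lesssim\ep^{1/2}e^{-\gamma|x-y|},\\
|(\bar Y-Y_h)(x)|\lesssim\ep^{1/2}e^{-\gamma|x|},
\end{gathered}\label{ker}
\end{equation}
and that $U$ obeys the same bounds as $V$.

To see this, let $u$ be a column of $(Re^{\tau\Delta})(\cdot,0)$, for any fixed $\tau>0$.
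Splitting $e^{\tau\Delta}$ into two equal factors and using stationarity, we find that $\|u(y)\|_r$ and $\|\nabla u(y)\|_r$ are bounded by Gaussian convolutions of the same quantities at $\tau/2$.
Bounds in $L^2(dy)$, with or without an exponential weight, thus imply pointwise bounds.
Conjugation by $e^{q\cdot x}$ changes the form $H+S^2$ by $O(|q|)$ on $H^1$.
Coercivity therefore gives $\int e^{2\gamma|y|}(|u|^2+|\nabla u|^2)\lesssim1$ in every realization.
This proves exponential decay of $\|u(y)\|_2$ and $\|\nabla u(y)\|_2$.

For higher moments, write $-\nabla\cdot C\nabla u=f$.
The weighted estimate bounds $f$ in $L^2\cap L^{6/5}$ in every realization.
Splitting the Coulomb field at unit distance, write a mollified point force at $y$ as $\nabla\cdot(g_1+g_2)$.
Here $g_1$ is bounded in $L^{6/5}$ and $g_2$ in $L^2$, uniformly in the mollification.
If $u_1,u_2$ are the corresponding static responses, reciprocity gives the mollified $u(y)$ as $\int(u_1+u_2)\cdot f$.
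The energy estimate bounds $u_2$ in $L^6$.
Equation (\ref{CZ}) with $p=6/5$, and Sobolev's inequality applied to $\|u_1(x)\|_r$, give $\int\|u_1\|_r^2\lesssim1$.
Hence $\|u(y)\|_r\lesssim1$ for all $r$, and interpolation with $r=2$ restores exponential decay.
It follows that $f=\nabla\cdot g$ with $\|g(x)\|_r\lesssim(1+|x|)^{-2}$.
Now Eq.~(\ref{CZ}) with $p=2$, the convolution bound, and the same interpolation give the first line of Eq.~(\ref{ker}).

For the other two lines, let $u_h$ be the homogenized counterpart of $u$, and put $\tilde u=u_h+\chi\nabla u_h$.
The usual two-scale identity \cite{JO} gives
\begin{align*}
(H+S^2)(u-\tilde u)={}&\nabla\cdot[(\chi a-\sigma)\nabla\nabla u_h-i\varphi b\nabla\tilde u]\\
&+(1-S^2)\chi\nabla u_h .
\end{align*}
By coercivity, Eq.~(\ref{corr}), and $\varphi\le\ep$, both $\|u-u_h\|_2$ and $\|\nabla u-W\nabla u_h\|_2$ are $O(\ep)$ in $L^2(dy)$.
The convolution argument makes these bounds pointwise.
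The inequality $\|F\|_3^2\le\|F\|_2\|F\|_6$ completes the proof of Eq.~(\ref{ker}).

All resonant scattering is now contained in
\begin{equation}
\cG=(1-i\eta-Y)^{-1},\qquad m=T\cG T .
\end{equation}
Here $0\le\eta\le1$ is an auxiliary damping, and we put $\Phi=\varphi+\eta$.
At $\eta=0$ one has $\cG=1+SGS$.
Since $Y^T=Y$ and $\im Y=\varphi U^\dagger bU$, the vector $\psi=\cG f$ obeys
\begin{equation}
\eta\|\psi\|^2+\varphi(U\psi,bU\psi)=\im(f,\cG f).\label{ward}
\end{equation}
Moreover, $u=RS\psi$ satisfies $Hu=S(f+i\eta\psi)$ and $(1-i\eta)\psi=f+Su$.
Testing the first relation with $u$ and using the second gives $\|\psi\|\lesssim\|U\psi\|+\|f\|+\eta\|\psi\|$.
Therefore
\begin{equation}
\Phi\|\cG f\|^2\lesssim|(f,\cG f)|+\|f\|^2 .\label{ward2}
\end{equation}
The same estimates hold for the adjoint, which is the complex conjugate.
Thus $\cG$ exists and $\|\cG\|\lesssim1/\Phi$.
Conjugation by $e^{q\cdot x}$ changes $Y$ by $O(|q|)$ in norm, so that in every realization
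\begin{equation}
|m(x,x')|+|\nabla m(x,x')|\lesssim\Phi^{-1}e^{-\gamma\Phi|x-x'|}.\label{CT}
\end{equation}
In spatial integrals of $m$ we may therefore discard events of negligible probability and distances beyond $\ep^{-4}$.

The second step is the Dyson equation.
Suppose that
\begin{equation}
m(x,x')\prec\Lambda,\qquad (m-\bar m)(x,x')\prec\beta ,\label{hyp}
\end{equation}
with $\Lambda\ge1$.
We have $\partial_yY=-U(y,\cdot)^TC'(y)U(y,\cdot)$ and $\partial_y\cG=\cG(\partial_yY)\cG$.
Equation (\ref{cov}) then gives $(1-i\eta-\bar Y)\bar\cG=1+\av{Z\cG}$ exactly, where
\begin{align*}
Z(x,x')=\int_0^1\!\! ds\!\iint\! dy\,dy'\,K(y-y')\,U^s(y,x)^TC'^s(y)&\\
\times\,(V^smV^T)(y,y')\,C'(y')\,U(y',x')&.
\end{align*}
We replace in turn $m$ by $\bar m$, each $V$ and $U$ by $WV_h$ and $WU_h$, and $C'$ by $a'$.
We then set $y'=y$ in the smooth deterministic factors.
By H\"older's inequality, Eq.~(\ref{ker}), and $\int|K|\lesssim\ep^3$, the total error in $\|\cdot\|_2$ is at most of order
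\begin{equation}
\ep^{3-\delta}(\beta+\ep^{1/2}\Lambda)\,e^{-\gamma|x-x'|}\label{err}
\end{equation}
for every $\delta>0$.
What remains is $\int dy\,U_h(y-x)^TF(y)U_h(y-x')$, with
\begin{gather*}
F(y)=\int_0^1\! ds\!\int\! dy'\,K(y-y')\,\Pi^s(y)\,n\,\Pi(y'),\\
n=(U_h\bar\cG U_h^T)(0,0)=(V_h\bar mV_h^T)(0,0)\prec\Lambda .
\end{gather*}

The field $F$ has mean $\av{XnX}$ and is self-averaging.
Indeed, for any deterministic weight $w$,
\begin{equation}
\Big\|\int w\,(F-\bar F)\Big\|_2\lesssim\lambda\,\ep^3|n|\,\|w\| .\label{self}
\end{equation}
This follows from Eq.~(\ref{poin}), applied to the pair $(\xi,\tilde\xi)$.
A derivative falling on $a'$ gives a local term whose moments are bounded by $w_1=|n|(\ep^3|w|+|K|*|w|)$.
A derivative falling on one of the four factors $W$ gives a term $\int g\cdot\partial_yW$, where $\|g\|_r\lesssim w_1$.
By reciprocity this term equals $(\nabla u\cdot a'W)(y)$, with $-\nabla\cdot a\nabla u=\nabla\cdot g$.
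Equations (\ref{corr}) and (\ref{CZ}) bound its integrated mean square by $\|w_1\|^2$, which proves Eq.~(\ref{self}).

Taking for $w$ a product of two entries of $U_h$, we see that replacing $F$ by $\bar F$ also costs at most (\ref{err}).
The result is the deterministic operator with symbol
\begin{equation}
\Sigma(k)=U_h(k)^\dagger\av{XnX}\,U_h(k)\prec\ep^3\Lambda .\label{Sig}
\end{equation}
Young's inequality bounds $\av{\|(Z-\Sigma)^\dagger f\|^2}^{1/2}$ by $\|f\|$ times the integral of (\ref{err}).
Using $\|\cG\|\lesssim1/\Phi$, we obtain for every $k$
\begin{equation}
(1-i\eta-\bar Y_P-\Sigma_P)\,\bar\cG_P-1\prec\frac{\ep^3}{\Phi}\,(\beta+\ep^{1/2}\Lambda).\label{dyson}
\end{equation}

To describe the left-hand side, note that $U_h(k)$ maps the unit polarization $P$ to $is_P(k)e_P$, and that
$$
s_P=\frac{kS}{v_P^2k^2-1+S^2},\quad 1-Y_{h,P}=\frac{v_P^2k^2-1}{v_P^2k^2-1+S^2},
$$
with $S=S_0e^{-k^2}$.
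By Eq.~(\ref{ker}), $\bar Y_P-Y_{h,P}$ and its derivative in $k$ are $O(\ep^{1/2})$.
Averaging $\im Y=\varphi U^\dagger bU$ gives
\begin{equation}
\im\bar Y_P=\varphi\,[s_P^2b_P+O(\ep^{1/2})].\label{imY}
\end{equation}
The real part of $1-\bar Y_P$ thus has a single simple zero $k_0$, close to $1/v_P$, and
\begin{equation}
|1-i\eta-\bar Y_P(k)|\gtrsim\Phi+\min(1,|k-k_0|).\label{low}
\end{equation}

The third step is to find $\Lambda$ and $\beta$.
We use two implications.
For $\eta_1>\eta$, with quantities at $\eta_1$ marked by a subscript 1,
\begin{equation}
\cG=\cG_1-i(\eta_1-\eta)\,\cG_1\cG .\label{res}
\end{equation}
By Eq.~(\ref{ward2}), $D=1+|m(x,x)|$ then obeys $D\lesssim D_1+(DD_1\Phi_1/\Phi)^{1/2}$, so that $D\lesssim D_1\Phi_1/\Phi$.
Inserting this in the off-diagonal elements of Eq.~(\ref{res}) gives
\begin{equation}
m_1\prec1\quad\Longrightarrow\quad m\prec\Phi_1/\Phi .\label{step}
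\end{equation}
Next, $\partial_ym=-(Vm)(y,\cdot)^TC'(y)(Vm)(y,\cdot)$.
H\"older's inequality gives $\int|Vm(y,0)|^4dy\le\int w(x)|m(x,0)|^4dx$, where
$$w(x)=\int dy\,|V(y,x)|\Big(\int|V(y,x')|\,dx'\Big)^3\prec1 .$$
Put $N=\int|m(x,0)|^4dx$.
For $N_0\ge1$, Eqs.~(\ref{poin}) and (\ref{CT}) and stationarity yield
\begin{equation}
N\prec N_0\quad\Longrightarrow\quad m-\bar m\prec\lambda N_0^{1/2}.\label{fluct}
\end{equation}

Fix a small $\delta>0$ and consider first $\Phi\ge\ep^{3-2\delta}$, where absorption exceeds scattering.
We show that
\begin{equation}
\bar m(x,0)\prec\frac1{1+|x|},\quad m-\bar m\prec\lambda,\quad N\prec1 .\label{weak}
\end{equation}
Assume that Eq.~(\ref{hyp}) holds with $\Lambda=\beta=\ep^{-\delta}$.
Then $\Sigma/\Phi$ and the error in Eq.~(\ref{dyson}) are $\prec\ep^\delta$.
By Eq.~(\ref{low}), $\int(k+k^2)e^{-k^2}|\bar\cG_P|\,dk\lesssim\ln(1/\ep)$.
The angular integrals in the Fourier transform are $O[(1+k|x|)^{-1}]$, which gives the first bound.
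Equation (\ref{ward2}) gives $\int|m-\bar m|^2dx\prec\Lambda/\Phi$, and so $N\prec1+\beta^2\Lambda/\Phi$.
By Eq.~(\ref{fluct}), any admissible $\beta$ can be improved to $\lambda+\ep^{\delta/2}\beta$.
A finite number of repetitions proves Eq.~(\ref{weak}), and in particular $m\prec1$.
Equation (\ref{step}) now supplies the assumption for $\Phi$ reduced by a further factor $\ep^\delta$.
The assumption is trivial at $\eta=1$, so finitely many reductions cover the whole range.

This iteration fails when scattering exceeds absorption.
For $\varphi<\ep^{3-2\delta}$ we pass directly from $\Phi_1=\ep^{3-2\delta}$ to $\eta=0$.
We bound the volume on which the wave can be large, by a duality argument of the Hal\'asz--Montgomery type \cite{Mon71}.
Put $\theta_1=\Phi_1/\varphi$, so that $m\prec\theta_1$ by Eq.~(\ref{step}).
Let $t$ be a column of $T(\cdot,0)$ and $\psi=\cG t$.
By Eq.~(\ref{res}), the corresponding column of $m$ is
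$$T\psi=T\cG_1t-ip,\qquad p=\eta_1T\cG_1\psi .$$
The first term has $L^4$ norm $\prec1$ by Eq.~(\ref{weak}).
For the second, Eqs.~(\ref{ward}) and (\ref{ward2}) give $\|p\|^2\le\|\psi\|^2\prec\theta_1/\varphi$ and, for every $f$,
\begin{equation}
|(f,p)|^2\le\eta_1^2\|\cG_1^\dagger Tf\|^2\|\psi\|^2\le\eta_1\|\psi\|^2\,|(f,m_1f)| .\label{dual}
\end{equation}
Let $E_z$ be the part of the ball $|x|\le\ep^{-4}$ where $|p|>z$, and take $f=p/|p|$ on $E_z$ and zero elsewhere.
The bounds (\ref{weak}) on $m_1$ hold simultaneously at all pairs of points in this ball, except with negligible probability.
This follows from a union bound on a fine grid and the gradient bound in Eq.~(\ref{CT}).
The integral of $1/|x-x'|$ over $E_z\times E_z$ is $O(|E_z|^{5/3})$.
For any $\delta'>0$, Eq.~(\ref{dual}) thus gives
$$z^2|E_z|^2\le\ep^{-\delta'}\theta_1^2\,\big(|E_z|^{5/3}+\lambda|E_z|^2\big).$$
When $z^2\ge z_0^2=2\ep^{-\delta'}\theta_1^2\lambda$, the last term can be absorbed, and $|E_z|\le8\ep^{-3\delta'}(\theta_1/z)^6$.
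We integrate this bound above $z_0$ and use $|p|^4\le z_0^2|p|^2$ below it.
Since $\varphi\ge\lambda^2/\theta_1$, the result is
$$N\prec\theta_1^4/\lambda+\theta_1^3\lambda/\varphi\le2\theta_1^4/\lambda .$$
Now apply Eq.~(\ref{fluct}) and recall that $\delta$ is arbitrary.
For every $\varphi$ in the theorem, Eq.~(\ref{hyp}) holds at $\eta=0$ with
\begin{equation}
\Lambda=\theta,\quad\beta=\theta^2\ep^{3/4},\quad\theta=\max(1,\ep^3/\varphi)\le\ep^{-\kappa}.
\end{equation}
The error in Eq.~(\ref{dyson}) is then $\prec\theta^3\ep^{3/4}+\theta^2\ep^{1/2}\le2\ep^{1/2-2\kappa}$.

The last step is to read off the line shape.
We have shown that $\bar\cG_P=[1+O(\ep^\nu)]/d_P$, where $d_P=1-\bar Y_P-\Sigma_P$.
By Eqs.~(\ref{Sig}) and (\ref{imY}),
\begin{align}
-\im d_P={}&s_P^2\,[\varphi b_P+e_P\cdot\av{X(\im n)X}e_P]\nonumber\\
&+O(\varphi\ep^{1/2}).\label{imd}
\end{align}
Equation (\ref{ward}) implies $\im n\ge0$.
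Let $k_*$ be the zero of ${\rm Re}\,d_P$.
At $k=1/v_P$, the slope of $1-Y_{h,P}$ is $c_P=2v_P/S^2$, and $s_P^2=c_P/(2v_P^3)$.
Define $k_P=k_*-d_P(k_*)/c_P$, so that $\im k_P\gtrsim\varphi$.
Compare $d_P$ with
$$\tilde d_P=\frac{v_P^2(k^2-k_P^2)}{v_P^2k^2-1+S^2}.$$
Their values at $k_*$, their slopes near $k_*$, and their values away from $k_*$ agree to relative accuracy $O(\ep^{1/2})$.
As $|\tilde d_P|\gtrsim|k-k_*|+\im k_P$ near $k_*$, it follows that $\bar\cG_P=[1+O(\ep^\nu)]/\tilde d_P$ for all $k$.
The relation $\bar G_P=(\bar\cG_P-1)/S^2$ now gives Eq.~(\ref{line}).

Finally, we insert this line shape in the definition of $n$.
The imaginary part of $1/\tilde d_P$ is a narrow Lorentzian of area $\pi/c_P$.
Integrating the relative error costs a logarithm, which is absorbed by starting from a slightly larger $\nu$.
Hence
\begin{align}
\im n&=\sum_{P'}\int\frac{d^3k}{(2\pi)^3}\,s_{P'}^2\,\im\bar\cG_{P'}\;e_{P'}\otimes e_{P'}\nonumber\\
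&=\sum_{P'}\frac{\av{e_{P'}\otimes e_{P'}}_{\rm dir}}{4\pi v_{P'}^5}+O(\ep^\nu).
\end{align}
Substitute this in Eq.~(\ref{imd}), and use $Q=O(\ep^3)$ and $\Gamma_P=-2v_P\,\im d_P(k_*)/c_P$.
Restoring units gives Eqs.~(\ref{main}) and (\ref{B}), and the proof is complete.

The theorem describes the quantity sought in picosecond acoustics, namely the decay of the coherent amplitude with distance at fixed frequency.
Consider a plane source whose profile has a smooth, compactly supported Fourier transform.
By Eq.~(\ref{line}), the mean displacement is this profile convolved with $ie^{ik_P|x|}/(2\rho v_P^2k_P)$.
The error is $O(\ep^\nu)$ relative to the amplitude near the source.
The decay is therefore exponential over a number of mean free paths that grows as $\ln(1/\ep)$.
The choice $b=a$ describes a purely harmonic solid probed at a complex frequency.
For $\varphi\ll\ep^3$, the theorem then gives its Rayleigh law with a resolution finer than the linewidth.

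Within this class of media, both questions raised above are answered.
Mixed terms and logarithmic enhancements are absent at leading order, even though the static strain around each heterogeneity is long ranged.
If they persist at long wavelengths in a glass, they require another ingredient, such as marginal stability or long-range correlations of the moduli.
Furthermore, Eq.~(\ref{B}) has the form of the Born result, with the covariance of the local moduli replaced by that of the relaxed moduli.
This replacement accounts exactly for nonaffine motion and multiple scattering.
It explains the proportionality seen in Ref.~\cite{Kap21}, and shows that the full tensor $Q$ is needed for the prefactor.

The difference from the Born result is explicit when the shear modulus is uniform and only the longitudinal modulus $M(x)$ fluctuates.
The local dilatation is then $M_h/M$ times the imposed one, with $M_h=\av{1/M}^{-1}$ \cite{Hil63}.
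Thus $\Pi=-M_h^2(1/M)'$ acting on dilatations, and Eqs.~(\ref{Q}), (\ref{B}), and (\ref{cov}) give
$$B_L=\frac{M_h^2}{4\pi v_L^3}\int{\rm Cov}\Big(\frac1{M(0)},\frac1{M(y)}\Big)\,dy .$$
At any contrast, the scattering in this case is set by the fluctuations of the compliance.

We now turn to silica.
Let $\Delta\mu$ be the shear modulus of the isotropic part of $X$, and put $V_\mu=\av{\Delta\mu^2}/(\rho v_T^2)^2$.
Then $V_\mu/\mathcal V$ is the relative variance of the orientation-averaged shear modulus of a large sample.
By isotropy, the isotropic and anisotropic parts of $X$ are uncorrelated, so they contribute separate nonnegative terms to Eq.~(\ref{B}).
Conversion into the two transverse waves through the isotropic part has the weight $4\av{\Delta\mu^2}\av{\cos^2\vartheta\sin^2\vartheta}_{\rm dir}=\frac8{15}\av{\Delta\mu^2}$, with $\vartheta$ the scattering angle.
Therefore
\begin{equation}
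B_L\ge\frac{2V_\mu}{15\pi v_L^2v_T}.\label{bound}
\end{equation}
The measured quartic attenuation is $A(\Omega/2\pi)^4$, with $A=0.33\pm0.02$~nm$^{-1}$THz$^{-4}$ \cite{Wan23}.
With $v_L=5940$~m/s and $v_T=3750$~m/s, Eq.~(\ref{bound}) gives
$$V_\mu\le\frac{15Av_L^3v_T}{32\pi^3}\simeq3.9\ {\rm nm}^3 .$$
The shear modulus of a 10~nm cube should thus fluctuate by no more than about 6\%, which static simulations can test.
If the soft-potential estimate of 0.23~nm$^{-1}$THz$^{-4}$ \cite{Ruf08,Wan23} is counted as an additional local loss in $\varphi b$, the limit falls to about 1.2~nm$^3$.

These numbers assume that silica is described by the model and that the measured $A$ is its long-wavelength value.
The constants in the error terms have not been evaluated, so the theorem does not give the accuracy of Eq.~(\ref{sum}) at a specified frequency.
The model omits density fluctuations, internal stresses, and individual soft resonators.
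The result also does not cover $\varphi=0$ or the Ioffe-Regel region.

In conclusion, the additive damping law used for vitreous silica is asymptotically exact for a viscoelastic solid with short-range disorder of any contrast.
It holds on both sides of the crossover between thermal damping and Rayleigh scattering.
The scattering coefficient is fixed by the static tensor $Q$, with no adjustable parameter.
Computing $Q$ for an atomistic model of silica, and comparing Eq.~(\ref{B}) with the measured $A$, would test whether elastic scattering accounts for the observed quartic damping.

\end{document}
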